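\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sm}{\setminus}
\newcommand{\til}{\tilde}
\newcommand{\rpt}{\rho_{\mathrm{pt}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem*{question*}{Question}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}
\numberwithin{equation}{section}

\title{Realizing rotation vectors by orbits on the torus}
\author{Claude}
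\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Handel proved that the rotation numbers of the individual orbits of a homeomorphism of the closed annulus form a closed set. We study the same problem for torus homeomorphisms isotopic to the identity. If the rotation set has nonempty interior, we show that each of its elements, including those on the boundary, is the rotation vector of an orbit. The orbit can be found in any essential compact invariant set, and after $n$ iterates it deviates from uniform motion by $O(\sqrt n)$, which is the best possible rate. It follows that the rotation vectors of orbits form a closed set, except possibly when the rotation set is a segment with at most one rational point. In that case closedness can fail: given a segment of irrational slope with one end at the origin, every analytic subset containing both ends is the set of rotation vectors of the orbits of some homeomorphism.
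\end{abstract}

\maketitle

All orbits of an orientation-preserving circle homeomorphism turn at the same average speed. On a surface, different orbits may have different speeds, and some have none at all. One of the first tasks of rotation theory is then to describe the speeds which occur.

For homeomorphisms of the closed annulus isotopic to the identity, Handel \cite{Han90} proved that the rotation numbers of the orbits that have one form a closed set. Koropecki \cite{Kor17} extended this to the orbits lying in an invariant annular continuum. He also showed that if the continuum is a circloid, then every number between the extreme rotation numbers is attained by an orbit in it.

Now let $f\colon\T^2\to\T^2$ be a homeomorphism isotopic to the identity, and $F\colon \R^2\to\R^2$ a lift. For $x\in\T^2$ put $\Delta_n(x)=F^n(\til x)-\til x$, where $\til x$ is any lift of $x$. The \emph{pointwise rotation set} is
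$$\rpt(F)=\Big\{\lim_{n\to\infty}\Delta_n(x)/n \ :\ x\in\T^2 \text{ and the limit exists}\Big\}.$$
This is the exact counterpart of the set in Handel's theorem, but it is hard to control. Most of the theory deals instead with the \emph{rotation set} $\rho(F)$ of Misiurewicz and Ziemian \cite{MZ89}, which consists of all limits of sequences $\Delta_{n_i}(x_i)/n_i$ with $n_i\to\infty$. This set is compact and convex, and it contains $\rpt(F)$.

The extreme points of $\rho(F)$ are realized by ergodic measures \cite{MZ89}. Interior points are realized by periodic orbits if they are rational \cite{Fra89}, and by compact invariant sets in general \cite{MZ91}. Moreover, every continuum in the interior is the set of accumulation points of $\Delta_n(x)/n$ for some $x$ \cite{LM91}. These results leave out the segments in the boundary of $\rho(F)$, and their methods cannot reach them: a vector in such a segment need not be realized by any ergodic measure, even if $\rho(F)$ has interior \cite{MZ91}. Whether every vector has a dynamical representative is one of the guiding questions of \cite{BdCH16}, where it is studied for a particular family of maps. To our knowledge, it has remained open whether $\rpt(F)=\rho(F)$ whenever $\rho(F)$ has interior, and whether $\rpt(F)$ is always closed. We show that the first answer is yes and the second is no.

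A compact set $E\subset \T^2$ is \emph{essential} if each of its neighborhoods contains a non-contractible loop. The whole torus is an example.

\begin{theoremain}\label{th:reali}
Suppose that $\rho(F)$ has nonempty interior. Then there is $C>0$ such that, for every essential compact invariant set $E$ and every sequence $(v_k)_{k\geq 0}$ in $\rho(F)$, some $y\in E$ satisfies
$$\Big\lvert\Delta_n(y)-\sum_{k=0}^{n-1}v_k\Big\rvert\leq C\sqrt n\quad\text{ for all } n\geq 1.$$
In particular:
\begin{itemize}
\item[(1)] Every $v\in\rho(F)$ is the rotation vector of a point of $E$, so $\rpt(F)=\rho(F)$;
\item[(2)] Every continuum in $\rho(F)$ is the set of accumulation points of $\Delta_n(y)/n$ for some $y\in E$.
\end{itemize}
\end{theoremain}

The rate $\sqrt n$ cannot be improved, even for constant sequences and real analytic area-preserving maps (Proposition \ref{pro:sharp}). Theorem \ref{th:reali} is deduced from a large-scale version of the specification property. It says that any sequence of orbit segments can be followed by a single orbit, with a bounded error on each segment and no waiting time between them.

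\begin{theoremain}\label{th:glue}
Suppose that $\rho(F)$ has nonempty interior. Then there is $M>0$ with the following property. Let $E$ be an essential compact invariant set, let $x_1,x_2,\dots$ be points of $\T^2$, let $n_1,n_2,\dots$ be nonnegative integers, and put $N_i=\sum_{j<i}n_j$. Then there is $y\in E$ such that
$$\abs{\Delta_k(f^{N_i}(y))-\Delta_k(x_i)}\leq M\quad\text{ for all } i\geq 1 \text{ and } 0\leq k\leq n_i.$$
\end{theoremain}

Repeating one segment indefinitely shows that $\Delta_n(x)$ is always within distance $M$ of $n\rho(F)$. This recovers the bounded deviation theorem of Le Calvez and Tal \cite{LCT18}, first proved by Addas-Zanata \cite{AZ15} for $C^{1+\epsilon}$ diffeomorphisms. We do not use that theorem.

Combining Theorem \ref{th:reali} with results of D\'avalos \cite{Dav18} and Koropecki \cite{Kor17}, we obtain a toral version of Handel's theorem.

\begin{corollarymain}\label{cor:closed}
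The set $\rpt(F)$ is closed, unless $\rho(F)$ is a nondegenerate segment containing at most one rational point.
\end{corollarymain}

Our last result shows that an exception is needed. Recall that a subset of $\R^n$ is \emph{analytic} if it is a continuous image of a Borel set. The set $\rpt(F)$ is always analytic, being the image of a Borel set under a Borel map (see \cite{Kec95}), and it contains the extreme points of $\rho(F)$. For a segment of irrational slope ending at the origin, there is no other restriction.

\begin{theoremain}\label{th:analytic}
Let $v\in\R^2$ be a vector of irrational slope and let $A\subset[0,1]$ be an analytic set containing $0$ and $1$. Then there is a continuous flow on $\T^2$ whose time-one map has a lift $F$ with
$$\rho(F)=\{av: a\in[0,1]\}\quad\text{ and }\quad \rpt(F)=\{av:a\in A\}.$$
In particular, the pointwise rotation set of a torus homeomorphism need not be closed, or even Borel.
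\end{theoremain}

The proof of Theorem \ref{th:glue} has parallels in \cite{Kor17}, which we follow in seeking orbits inside a given invariant set. There, a long subcontinuum of a lifted circloid is shown to pass near every boundary point in a given window, so that a continuum which is stretched by the dynamics can be used to link pieces of orbits. A pseudo-Anosov model relative to a finite set is then used to find further orbits inside the given continuum. On the torus, length alone is not enough, because a long continuum may be contracted. We use the pseudo-Anosov model of Llibre and MacKay \cite{LM91}, and the estimates behind Handel's global shadowing \cite{Han85} (see also \cite{Fat90}), to tell the two kinds of long continua apart. We then prove that every continuum of one kind meets every continuum of the other. Unlike global shadowing, this gives access to all orbit segments of $f$, including those whose speed does not occur in the model.

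Stable and unstable continua for these maps were also studied by Garc\'ia-Sassi and Tal \cite{GST24}, and a related picture in the fine curve graph is due to Hensel and Le Roux \cite{HLR25}. The passage from specification to prescribed averages goes back to Sigmund \cite{Sig74}. The flows in Theorem \ref{th:analytic} refine the classical example of an irrational flow with a stopping point (see \cite{FM90}).

We do not know which pointwise rotation sets occur when $\rho(F)$ is a segment without rational points. Also, our examples are only continuous, which leaves the following.

\begin{question*}
Is $\rpt(F)$ closed whenever $f$ is a $C^\infty$ diffeomorphism?
\end{question*}

\section{General definitions and topological properties}\label{sec:top}

A continuum is a nonempty compact connected metric space. We will often need to cut a continuum down to a given size.

\begin{lemma}\label{lem:cut}
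Let $\delta$ be a continuous pseudo-metric on a continuum $X$, and suppose that the $\delta$-diameter of $X$ is at least $L>0$. Then every $z\in X$ belongs to a subcontinuum whose $\delta$-diameter lies in $[L,2L]$.
\end{lemma}
\begin{proof}
Let $B=\{x\in X:\delta(z,x)\leq L\}$. If $B=X$, take $X$ itself. Otherwise, by the boundary bumping theorem, the component of $B$ containing $z$ meets the boundary of $B$ in $X$. It therefore contains a point at $\delta$-distance $L$ from $z$.
\end{proof}

Let $\Phi$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed oriented surface $\Sigma$ of genus at least $2$, with dilatation $\lambda>1$. The invariant foliations define a metric on $\Sigma$ which is flat except at finitely many singular points, where the cone angle is $k\pi$ with $k\geq 3$. In flat coordinates $(x,y)$ the unstable leaves are horizontal, the stable leaves are vertical, and $\Phi$ has derivative $\pm\,\mathrm{diag}(\lambda,\lambda^{-1})$.

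Let $d$ be the lifted metric on the universal cover $\til\Sigma$. For $a,b\in\til\Sigma$, let $d_u(a,b)$ be the infimum of the horizontal variation $\int\abs{dx}$ over piecewise smooth paths from $a$ to $b$. Define $d_s(a,b)$ in the same way using the vertical variation $\int\abs{dy}$. These are pseudo-metrics invariant under deck transformations, and every lift of $\Phi$ multiplies $d_u$ by $\lambda$ and $d_s$ by $\lambda^{-1}$. We write $\diam_u$ and $\diam_s$ for the corresponding diameters.

The following facts are standard; see \cite[Expos\'es 5 and 9]{FLP12} and \cite{Str84}.
\begin{itemize}
\item[(F1)] The space $\til\Sigma$ is homeomorphic to $\R^2$, its closed balls are compact, and any two points are joined by a unique geodesic. Horizontal and vertical paths without backtracking are geodesics. In particular, a leaf with no singular point is a properly embedded line.
\item[(F2)] The geodesic from $a$ to $b$ has horizontal variation $d_u(a,b)$ and vertical variation $d_s(a,b)$. Hence $\max\{d_u,d_s\}\leq d\leq d_u+d_s$.
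\item[(F3)] No horizontal or vertical segment has two singular endpoints. Every horizontal or vertical ray without singular points has dense projection to $\Sigma$.
\end{itemize}

The next lemma plays the role that the density of long subcontinua of a circloid plays in \cite{Kor17}.

\begin{lemma}\label{lem:cross}
For every $\kappa>0$ there is $L>0$ with the following property. If $X,Y\subset\til\Sigma$ are continua such that
$$\diam_s X\leq\kappa,\quad \diam_u X\geq L,\quad \diam_u Y\leq\kappa,\quad \diam_s Y\geq L,$$
then $X$ meets the image of $Y$ under some deck transformation.
\end{lemma}
\begin{proof}
If $X$ and $Y$ have disjoint projections to $\Sigma$, then so do small connected open neighborhoods of them. Thus, after replacing $\kappa$ by $\kappa+1$, it suffices to treat paths.

Suppose that the lemma fails. Then for each $n$ there are paths $\alpha_n,\beta_n$ with disjoint projections such that $\diam_s\alpha_n\leq\kappa$ and $\diam_u\beta_n\leq\kappa$, the endpoints of $\alpha_n$ are at $d_u$-distance at least $n$, and those of $\beta_n$ are at $d_s$-distance at least $n$. Let $\gamma_n$ and $\gamma_n'$ be the geodesics with the same endpoints as $\alpha_n$ and $\beta_n$, respectively. We first arrange that these geodesics cross.

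By (F2), the vertical variation of $\gamma_n$ is at most $\kappa$. Dividing $\gamma_n$ into $\lfloor\sqrt n\rfloor$ pieces of equal length, we find a piece of length at least $\sqrt n$ and vertical variation at most $\kappa/\lfloor\sqrt n\rfloor$. After moving each $\alpha_n$ by a deck transformation and passing to a subsequence, these pieces converge locally uniformly to a geodesic ray $\gamma$. The pseudo-metric $d_s$ vanishes on $\gamma$, so $\gamma$ is horizontal. By (F3) it contains at most one singular point, and each of its subrays has dense projection. In the same way, we may assume that pieces of $\gamma_n'$ converge to a vertical ray $\gamma'$.

By density, the projections of any subray of $\gamma$ and any subray of $\gamma'$ cross each other. So, after applying one deck transformation to all the $\beta_n$, we may assume that $\gamma$ and $\gamma'$ cross at a point from which each of them extends for a length $3\kappa+1$ in both directions without meeting a singular point.

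Fix a large $n$. Then $\gamma_n$ and $\gamma_n'$ cross transversally at a point $p$, which is their only common point by (F1). Moreover, we can choose $a_-,a_+$ in the interior of $\gamma_n$, one on each side of $p$, so that:
\begin{itemize}
\item $d_u(a_\pm,p)>3\kappa$;
\item the vertical leaf $V_\pm$ through $a_\pm$ has no singular point and is transverse to $\gamma_n$ at $a_\pm$.
\end{itemize}
Here we used that only countably many leaves are singular. Choose similarly $b_\pm\in\gamma'_n$ with $d_s(b_\pm,p)>3\kappa$, lying on nonsingular horizontal leaves $H_\pm$. Let $I\subset\gamma_n$ be the segment from $a_-$ to $a_+$, and $J\subset\gamma'_n$ the segment from $b_-$ to $b_+$.

By (F1), $\gamma_n$ crosses each line $V_\pm$ exactly once. Thus $V_\pm$ separates the endpoints of $\alpha_n$, and therefore meets $\alpha_n$. Let $\alpha^*$ be a path which runs from $a_-$ along $V_-$ to $\alpha_n$, then along $\alpha_n$ to $V_+$, and then along $V_+$ to $a_+$. Since $\diam_s(\alpha_n\cup\gamma_n)\leq2\kappa$, its two vertical pieces have length at most $2\kappa$. Hence the loop $\alpha^*I^{-1}$ lies within $d_s$-distance $3\kappa$ of $p$, and so it is disjoint from $H_-\cup H_+$. The lines $H_\pm$ are unbounded, so this loop has winding number $0$ around both $b_-$ and $b_+$.

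Symmetrically, there is a path $\beta^*\subset H_-\cup\beta_n\cup H_+$ from $b_-$ to $b_+$ such that the loop $\beta^*J^{-1}$ is disjoint from $V_-\cup V_+$. It has winding number $0$ around both $a_-$ and $a_+$. The algebraic intersection numbers therefore satisfy
$$\alpha^*\cdot\beta^*=I\cdot\beta^*=I\cdot J=\pm1,$$
so $\alpha^*$ meets $\beta^*$. But $\alpha^*$ avoids $H_\pm$ and $\beta^*$ avoids $V_\pm$, so $\alpha^*\cap\beta^*\subset\alpha_n\cap\beta_n=\emptyset$, a contradiction.
\end{proof}

\section{Dynamical definitions and previous results}\label{sec:dyn}

In this section and the next, $f$ is a homeomorphism of $\T^2=\R^2/\Z^2$ isotopic to the identity, $F$ is a lift, and $D=\max\abs{\Delta_1}$. Note that $\Delta_{m+n}=\Delta_m+\Delta_n\circ f^m$.

\subsection{Rotation sets}
We collect what we need from the work of Misiurewicz and Ziemian.

\begin{theorem}[\cite{MZ89}]\label{th:mz}
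\leavevmode
\begin{itemize}
\item[(1)] The set $\rho(F)$ is compact and convex, and it consists of the integrals $\int\Delta_1\,d\mu$ with $\mu$ an invariant Borel probability.
\item[(2)] The extreme points of $\rho(F)$ belong to $\rpt(F)$, so $\rho(F)=\conv\rpt(F)$.
\item[(3)] For every $n$, each point of $\conv F^n([0,1]^2)$ is within distance $\sqrt2$ of $F^n([0,1]^2)$.
\end{itemize}
\end{theorem}

It follows that any vector of the rotation set is realized, up to a uniform error, by an orbit segment of any given length.

\begin{lemma}\label{lem:segment}
For every $v\in\rho(F)$ and $n\geq 1$ there is $x\in\T^2$ with $\abs{\Delta_n(x)-nv}\leq5$.
\end{lemma}
\begin{proof}
By Theorem \ref{th:mz}(1), $nv=\int\Delta_n\,d\mu$ for some $\mu$, so $nv\in\conv\Delta_n(\T^2)$. The Hausdorff distance between $\Delta_n(\T^2)$ and $F^n([0,1]^2)$ is at most $\sqrt2$, and the same holds for their convex hulls. By Theorem \ref{th:mz}(3), the distance from $nv$ to $\Delta_n(\T^2)$ is at most $3\sqrt2<5$.
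\end{proof}

\subsection{Annular dynamics}
The next two results are used only for Corollary \ref{cor:closed}. An \emph{essential annular continuum} in an annulus is a continuum in its interior whose complement has exactly two components, which separates the two boundary circles (or the two ends).

\begin{theorem}[\cite{Dav18}]\label{th:davalos}
If $\rho(F)$ is a nondegenerate segment of rational slope containing rational points, then there are a lift $G$ of a positive power of $f$ and $u\in\Z^2\sm\{0\}$ such that $\langle G^n(z)-z,u\rangle$ is bounded uniformly in $z\in\R^2$ and $n\in\Z$.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{Kor17}}]\label{th:koro}
Consider a homeomorphism of the closed annulus isotopic to the identity, a lift of it, and an invariant essential annular continuum $K$. The rotation numbers of those points of $K$ which have one form a closed set.
\end{theorem}

\subsection{A pseudo-Anosov model}
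The following is essentially due to Llibre and MacKay \cite{LM91}. We pass to a branched cover so as to work on a closed surface.

\begin{proposition}\label{pro:model}
Suppose that $\rho(F)$ has nonempty interior. Then there are an integer $q\geq1$, a closed oriented surface $\Sigma$ of genus $3$, a branched double covering $\varpi\colon\Sigma\to\T^2$ and a homeomorphism $g\colon\Sigma\to\Sigma$ such that $\varpi g=f^q\varpi$ and $g$ is isotopic to an orientation-preserving pseudo-Anosov homeomorphism $\Phi$.
\end{proposition}
\begin{proof}
By \cite{Fra89}, every rational vector in the interior of $\rho(F)$ is the rotation vector of a periodic point. So for some $q$ there is a set $P$ of four fixed points of $f^q$ whose rotation vectors are distinct and not all on one line.

Suppose that a power $f^m$, with $m$ a positive multiple of $q$, is isotopic relative to $P$ to a map $f'$ preserving a simple closed curve $\gamma\subset\T^2\sm P$. Some lift $F'$ of $f'$ agrees with $F^m$ on the preimage of $P$.

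If $\gamma$ bounds a disk, then $F'$ maps each lift of that disk to an integer translate. All points of $P$ in the disk then have the same rotation vector, so there is at most one of them. If $\gamma$ is non-contractible, its lifts cut the plane into strips, which $\Z^2$ permutes transitively. Since $F'$ commutes with $\Z^2$, it shifts all strips by the same amount. The four rotation vectors then lie on a line parallel to the homology class of $\gamma$, which is false.

Thus the isotopy class of $f^q$ relative to $P$ is neither reducible nor of finite order. By Thurston's classification \cite{Thu88}, it contains a map $\phi$ which is pseudo-Anosov relative to $P$, with one-prong singularities allowed at $P$.

Since $P$ has even cardinality, there is a homomorphism $H_1(\T^2\sm P)\to\Z/2\Z$ which is nonzero on the small loop around each point of $P$. There are finitely many such homomorphisms, so after replacing $q$ by a multiple we may assume that $f^q$ preserves one of them. Let $\varpi\colon\Sigma\to\T^2$ be the corresponding double covering, branched at $P$. Then $f^q$ lifts to a homeomorphism $g$, and the isotopy relative to $P$ lifts to an isotopy from $g$ to a lift $\Phi$ of $\phi$. The number of prongs at each point of $P$ is doubled in $\Sigma$, so $\Phi$ is a pseudo-Anosov homeomorphism of the closed surface $\Sigma$.
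\end{proof}

\section{Realizing rotation vectors on essential sets}\label{sec:reali}

We begin with the gluing of orbit segments.

\begin{proof}[Proof of Theorem \ref{th:glue}]
Let $q,\Sigma,\varpi,g,\Phi$ be given by Proposition \ref{pro:model}, and use the notation of Section \ref{sec:top}. Let $\til g$ and $\til\Phi$ be lifts to $\til\Sigma$ joined by a lift of the isotopy. By compactness of $\Sigma$, there is $c>0$ such that
$$d(\til g(z),\til\Phi(z))\leq c\quad\text{and}\quad d(\til g^{-1}(z),\til\Phi^{-1}(z))\leq c\quad\text{ for all }z\in\til\Sigma.$$
Hence every compact set $Z$ satisfies
$$\diam_s\til g(Z)\leq\lambda^{-1}\diam_s Z+2c,\qquad \diam_u\til g(Z)\geq\lambda\diam_u Z-2c.$$
Put $\kappa=1+2c\lambda/(\lambda-1)$. These inequalities give:
\begin{itemize}
\item[(a)] $\diam_s\til g^n(Z)\leq\max\{\kappa,\diam_s Z\}$ for all $n\geq0$, and $\diam_s\til g^n(Z)\leq\kappa$ for all large $n$;
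\item[(b)] if $\diam_u Z\geq\kappa$, then $\diam_u\til g^n(Z)\geq\diam_u Z$ for all $n\geq0$.
\end{itemize}
The same statements hold for $\til g^{-1}$ with $u$ and $s$ interchanged; we call them (a$'$) and (b$'$).

Let $L\geq\kappa$ be given by Lemma \ref{lem:cross}. Consider the two families of continua in $\til\Sigma$
\begin{align*}
\cU&=\{X:\diam_s X\leq\kappa,\ \diam_u X\geq L\},\\
\cS&=\{Y:\diam_u Y\leq\kappa,\ \diam_s Y\geq L\}.
\end{align*}
By the properties above, $\til g$ maps $\cU$ into itself and $\til g^{-1}$ maps $\cS$ into itself.

Let $\psi\colon\til\Sigma\to\R^2$ be a lift of the composition $\til\Sigma\to\Sigma\to\T^2$. Precomposing $\psi$ with a deck transformation changes it by an integer translation. Since $\Sigma$ is compact, there is $R>0$ such that
\begin{equation}\label{eq:psi}
d(a,b)\leq6L\implies\abs{\psi(a)-\psi(b)}\leq R.
\end{equation}
Moreover, $\psi\til g=G\psi$ for some lift $G$ of $f^q$. None of these choices depends on $E$. Let $\til E$ be the preimage of $E$ in $\til\Sigma$. It is closed, and invariant under $\til g$ and under deck transformations.

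\begin{claim}\label{cl:start}
The set $\til E$ contains an element of $\cU$ or an element of $\cS$.
\end{claim}
\begin{proof}
The $1/j$-neighborhood of $E$ contains a non-contractible loop, which we may take disjoint from the branch values of $\varpi$. Running along it infinitely many times and lifting, we obtain a path in $\til\Sigma$. This path is unbounded, because its image under $\psi$ is. Take a subpath of diameter $2L$ and move it by a deck transformation so that it meets a fixed compact set.

As $j\to\infty$, a subsequence of these paths converges in the Hausdorff topology to a continuum $X\subset\til E$ of diameter $2L$. By (F2), either $\diam_u X\geq L$ or $\diam_s X\geq L$. In the first case, $\til g^n(X)\in\cU$ for large $n$ by (a) and (b). In the second, $\til g^{-n}(X)\in\cS$ for large $n$.
\end{proof}

\begin{claim}\label{cl:step}
Let $X\in\cU$, $x\in\Sigma$ and $n\geq0$. Then there are a lift $\til x$ of $x$ and a continuum $Z\subset X$ such that $\til g^n(Z)\in\cU$ and
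$$d(\til g^k(z),\til g^k(\til x))\leq6L\quad\text{ for all $z\in Z$ and } 0\leq k\leq n.$$
\end{claim}
\begin{proof}
Start with any lift $\til x$, and let $Y_0$ be a vertical geodesic of length $L$ issuing from $\til g^n(\til x)$. Then $Y_0\in\cS$, so $\til g^{-n}(Y_0)$ is an element of $\cS$ containing $\til x$. By Lemma \ref{lem:cut}, it has a subcontinuum $Y\ni\til x$ with $L\leq\diam_s Y\leq2L$. In particular $Y\in\cS$.

For $0\leq k\leq n$, we have $\diam_s\til g^k(Y)\leq2L$ by (a). We also have $\diam_u\til g^k(Y)\leq\kappa$, because $\til g^k(Y)\subset\til g^{k-n}(Y_0)\in\cS$. Thus
\begin{equation}\label{eq:Y}
\diam\til g^k(Y)\leq3L\quad\text{ for }0\leq k\leq n.
\end{equation}
Since $\til g$ normalizes the deck group, \eqref{eq:Y} remains true when $\til x$ and $Y$ are moved by a deck transformation. By Lemma \ref{lem:cross}, we may therefore assume that there is a point $z_0\in X\cap Y$.

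Now apply Lemma \ref{lem:cut} to $\til g^n(X)\in\cU$. We get a subcontinuum $X'\ni\til g^n(z_0)$ with $L\leq\diam_u X'\leq2L$, and so $X'\in\cU$. Let $Z=\til g^{-n}(X')\subset X$. For $0\leq k\leq n$, we have $\diam_u\til g^k(Z)\leq2L$ by (a$'$), and $\diam_s\til g^k(Z)\leq\kappa$ because $\til g^k(Z)\subset\til g^k(X)\in\cU$. Thus $\diam\til g^k(Z)\leq3L$. Since $z_0\in Y\cap Z$, this and \eqref{eq:Y} prove the claim.
\end{proof}

\begin{claim}\label{cl:finite}
Let $x_1,\dots,x_m\in\Sigma$ and $n_1,\dots,n_m\geq0$, and put $N_i=\sum_{j<i}n_j$. Then there are $z\in\til E$ and lifts $\til x_i$ of $x_i$ such that
$$d(\til g^{N_i+k}(z),\til g^k(\til x_i))\leq6L\quad\text{ for $1\leq i\leq m$ and }0\leq k\leq n_i.$$
\end{claim}
\begin{proof}
Suppose that $\til E$ contains some $X_1\in\cU$. Given $X_i\in\cU$, apply Claim \ref{cl:step} to $X_i$, $x_i$ and $n_i$ to get $Z_i\subset X_i$, and put $X_{i+1}=\til g^{n_i}(Z_i)$. The continua $\til g^{-N_i}(Z_i)$ form a decreasing sequence in $X_1$. Any point $z$ of the last one has the required property.

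Otherwise, $\til E$ contains an element of $\cS$ by Claim \ref{cl:start}. In this case we run the same argument for $\til g^{-1}$, with the roles of $u$ and $s$ interchanged. We apply it to the same orbit segments, read backwards and in reverse order. If $z'\in\til E$ is the resulting point, then $z=\til g^{-N_{m+1}}(z')$ has the required property.
\end{proof}

Project Claim \ref{cl:finite} to $\T^2$, using \eqref{eq:psi} at times $0$ and $k$. The difference of the displacements of two points does not depend on the lift of $f^q$. Thus the conclusion of the theorem holds for $f^q$ and any finite sequence of segments, with constant $2R$. The conditions on $y$ are closed and $E$ is compact, so it holds for infinite sequences as well.

It remains to pass from $f^q$ to $f$. Given $x_i$ and $n_i$ as in the theorem, put $N_i'=\lfloor N_i/q\rfloor$ and $n_i'=N'_{i+1}-N'_i\geq\lfloor n_i/q\rfloor$. By what we have proved, there is $y\in E$ with
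$$\big\lvert\Delta_{qj}(f^{qN_i'}(y))-\Delta_{qj}(x_i)\big\rvert\leq2R\quad\text{ for all $i$ and }0\leq j\leq n_i'.$$
Given $0\leq k\leq n_i$, take $j=\lfloor k/q\rfloor$. Then $\Delta_k(x_i)$ is within $qD$ of $\Delta_{qj}(x_i)$, and $\Delta_k(f^{N_i}(y))$ is within $3qD$ of $\Delta_{qj}(f^{qN_i'}(y))$. The theorem follows with $M=2R+4qD$.
\end{proof}

To realize a given vector, we glue segments of increasing lengths.

\begin{proof}[Proof of Theorem \ref{th:reali}]
Let $n_i=i$, so that $N_i=i(i-1)/2$. Since $\rho(F)$ is convex, Lemma \ref{lem:segment} provides points $x_i$ with
$$\Big\lvert\Delta_i(x_i)-\sum_{N_i\leq k<N_{i+1}}v_k\Big\rvert\leq5.$$
Let $y\in E$ be given by Theorem \ref{th:glue}. For $n\geq1$, choose $m$ with $N_m\leq n<N_{m+1}$. Then $n-N_m\leq m-1\leq\sqrt{2n}$. Each of the first $m-1$ segments contributes an error of at most $M+5$, and each of the remaining $n-N_m$ iterates contributes at most $2D$. Therefore
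$$\Big\lvert\Delta_n(y)-\sum_{k<n}v_k\Big\rvert\leq(M+5+2D)\sqrt{2n}.$$
Taking a constant sequence gives (1).

For (2), let $\Lambda\subset\rho(F)$ be a continuum. Choose a sequence $(w_j)$ in $\Lambda$ which accumulates at every point of $\Lambda$ and satisfies $\abs{w_{j+1}-w_j}\to0$. Put $v_k=w_j$ for $j!\leq k<(j+1)!$, and $v_0=w_1$. The average of the first $(j+1)!$ terms is $w_j+o(1)$. For $j!\leq n\leq(j+1)!$, the average of the first $n$ terms lies on the segment joining $w_j$ to the average of the first $j!$ terms, so it is also $w_j+o(1)$. Hence the averages accumulate exactly on $\Lambda$, and so does $\Delta_n(y)/n$.
\end{proof}

We now check that the rate is optimal, using a standard composition of two shears.

\begin{proposition}\label{pro:sharp}
Let $\varphi(t)=\sin^2(\pi t)$, and let $F(x,y)=(x',y+\varphi(x'))$ with $x'=x+\varphi(y)$. Then $\rho(F)=[0,1]^2$, and for $v=(1/2,1)$ every $z\in\T^2$ satisfies
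$$\limsup_{n\to\infty}\frac{\abs{\Delta_n(z)-nv}}{\sqrt n}\geq\frac1{14}.$$
\end{proposition}
\begin{proof}
The function $\Delta_1$ takes values in $[0,1]^2$. The four points of $\{0,1/2\}^2$ are fixed in $\T^2$ and realize the four corners. Thus $\rho(F)=[0,1]^2$.

Let $(x_k,y_k)$ be a lifted orbit of $z$, and put $\epsilon_k=\cos^2(\pi x_{k+1})$. Then
$$x_{k+1}-x_k=\varphi(y_k),\qquad y_{k+1}-y_k=1-\epsilon_k.$$
Let $e_n=\max_{k\leq n}\abs{\Delta_k(z)-kv}$. The second equation gives $\sum_{k<n}\epsilon_k\leq e_n$.

Put $\eta=1/30$, so that $\eta<\sin^2(\pi/16)$. Suppose that $0\leq a<b\leq n$ and $\sum_{a\leq k<b}\epsilon_k\leq\eta$. Then $x_k$ is within $1/16$ of $1/2+\Z$ for $a<k\leq b$. Hence $\varphi(y_k)\in[0,1/8]\cup[7/8,1]$ for $a<k<b$. Consecutive values of $\varphi(y_k)$ differ by at most $\pi\eta<3/4$, so they all lie in the same one of these two intervals. It follows that
$$\tfrac38(b-a-1)\leq\abs{x_b-x_{a+1}-\tfrac12(b-a-1)}\leq2e_n.$$

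Consequently, the sum of $\epsilon_k$ over any $\lfloor6e_n\rfloor+2$ consecutive indices in $[0,n)$ exceeds $\eta$. This gives $e_n\geq\eta\lfloor n/(6e_n+2)\rfloor$, and so $\liminf e_n/\sqrt n\geq\sqrt{\eta/6}>1/14$. The proposition follows.
\end{proof}

\section{Handel's theorem on the torus}\label{sec:handel}

We first prove the positive statement.

\begin{proof}[Proof of Corollary \ref{cor:closed}]
If $\rho(F)$ is a point or has nonempty interior, then $\rpt(F)=\rho(F)$, by Theorem \ref{th:mz}(2) or by Theorem \ref{th:reali}. There remains the case of a segment containing two rational points, to which Theorem \ref{th:davalos} applies.

Passing to a power, changing the lift and conjugating by an element of $\mathrm{SL}(2,\Z)$ all change $\rpt(F)$ by an invertible affine map. We may therefore assume that the second coordinate of $\Delta_n$ is bounded in absolute value by a constant $b$, for all $n\in\Z$.

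Let $\hat f$ be the map induced by $F$ on $\T^1\times\R$, and let $B=\T^1\times[-b,b+1]$. Every iterate of $B$ meets $B$ and is contained in $\T^1\times[-2b,2b+1]$. So the closure of the union of these iterates is an invariant continuum. Adding its bounded complementary components, we obtain an invariant essential annular continuum $K\supset B$.

By the Schoenflies theorem, there is a homeomorphism of a large closed annulus, isotopic to the identity, which agrees with $\hat f$ on a smaller closed annulus containing $K$. By Theorem \ref{th:koro}, the set $\rho_K$ of rotation numbers of points of $K$ is closed. Since $K$ projects onto $\T^2$, we have $\rpt(F)=\rho_K\times\{0\}$.
\end{proof}

The rest of the section concerns Theorem \ref{th:analytic}. The flow will be a time change of a linear flow, so the main task is to choose its return time to a circle. Fix an irrational $\alpha$ and let $R(x)=x+\alpha$ on $\T^1$. For a function $u$ on $\T^1$, write $S_nu(x)=\sum_{k=1}^nu(R^k(x))$.

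\begin{proposition}\label{pro:roof}
Let $\Theta\subset[0,\infty)$ be an analytic set containing $0$. Then there is a continuous function $r\colon\T^1\to[1,\infty]$, infinite at some point, such that the finite numbers of the form $\lim_{n\to\infty}S_nr(x)/n$, with $x\in\T^1$, are exactly the elements of $2+\Theta$.
\end{proposition}

The idea is to place tall thin spikes along the orbits of a Cantor set $K$. Their heights determine the averages along these orbits. They are so thin that no other orbit can collect them at a steady rate.

\begin{proof}
Say that $U\subset\T^1$ has \emph{return time at least $T$} if $R^n(U)\cap U=\emptyset$ for $0<\abs n<T$. There is a Cantor set $K$ disjoint from $R^n(K)$ for all $n\neq0$. To build it, at the $m$-th step choose two points inside each interval of the previous step, all on distinct orbits. Surround them by closed intervals so small that their union has return time at least $m$. By compactness, $K$ has open neighborhoods with arbitrarily large return time.

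\smallskip
\emph{The heights.} Identify $K$ with $\{0,1\}^\N$, and let $\cN\subset K$ be the set of sequences with infinitely many ones. It is homeomorphic to $\N^\N$, so there is a continuous surjection $\xi\colon\cN\to\Theta$ (see \cite{Kec95}).

Given $x\in K$ and $i\geq1$, let $\ell$ be the position of the last one among the first $i$ digits of $x$, with $\ell=0$ if there is none. Let $x^{(\ell)}$ consist of the first $\ell$ digits of $x$ followed by ones, and put
$$\phi_i(x)=\xi(x^{(\ell)})+\frac{1+(-1)^i}{\ell+1}.$$
The functions $\phi_i\colon K\to[0,\infty)$ are locally constant. The sequence $\phi_i(x)$ converges to $\xi(x)$ if $x\in\cN$, and has no limit otherwise.

The return times of $0$ to any of its neighborhoods have bounded gaps. So there are integers $0=t_0<t_1<\cdots$ such that $t_{m+1}/t_m\to1$ and $t_m\alpha\to0$ in $\T^1$. Divide the positive integers into consecutive finite blocks, and for $m$ in the $i$-th block put
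$$h_m=(t_m-t_{m-1})\,\phi_i,\qquad a_m=(h_1+\dots+h_m)/t_m.$$
Choose the $i$-th block so long that $\abs{a_m-\phi_i}\leq1/i$ on $K$ when $m$ is its last element. Within the $i$-th block, $a_m(x)$ stays between $\phi_i(x)$ and its value at the end of the previous block. Thus $a_m(x)$ has a finite limit if and only if $\phi_i(x)$ does, and the limits agree. Since $t_{m+1}/t_m\to1$, we conclude that
\begin{equation}\label{eq:theta}
\text{the finite limits of }\ \frac1n\sum_{t_m\leq n}h_m(x),\ x\in K,\ \text{ form the set }\Theta.
\end{equation}

\smallskip
\emph{The widths.} Let $B_m=1+\max h_m$, and let $W_m$ be the $1/m$-neighborhood of $K$. For each $m\geq1$ choose, in this order:
\begin{itemize}
\item an integer $P_m\geq m(B_1+\dots+B_m)$;
\item an open neighborhood $V_m$ of $K$ with return time at least $P_m$;
\item an integer $m^*>m$ such that $W_j\cup R^{t_j}(W_j)\subset V_m$ for all $j\geq m^*$;
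\item an integer $T_m\geq P_m+t_{m^*}$, increasing with $m$;
\item an integer $Q_m>\max\{2T_m,\,2^mB_m\}$;
\item an open neighborhood $U_m\subset W_m$ of $K$, decreasing with $m$, with return time at least $Q_m$.
\end{itemize}
Since $t_m<Q_m$, the sets $U_m$ and $R^{t_m}(U_m)$ are disjoint. Let $u_m\geq0$ be a continuous function vanishing outside their union, such that $u_m\leq1$ on $U_m$, $u_m\leq B_m-1$ on $R^{t_m}(U_m)$, and
$$u_m(x)=1,\qquad u_m(R^{t_m}(x))=h_m(x)\qquad\text{ for }x\in K.$$
Then $\int u_m\leq B_m/Q_m\leq2^{-m}$. Define
$$r=c+\sum_{m\geq1}u_m,\qquad\text{where } c=2-\sum_{m\geq1}\int u_m\geq1.$$
The supports of the $u_m$ accumulate only on $K$, so the sum is locally finite outside $K$. It tends to $\infty$ at every point of $K$, since each $u_m$ is continuous and equal to $1$ there. Hence $r\colon\T^1\to[1,\infty]$ is continuous, and $r^{-1}(\infty)=K$.

Call $k\in\Z$ a \emph{visit} of $x$ to $U_m$ if $R^k(x)\in U_m$. A visit $k$ accounts for the values of $u_m$ at times $k$ and $k+t_m$, whose sum is at most $B_m$. Only visits with $-t_m<k\leq n$ contribute to $S_nu_m(x)$, and distinct visits are at least $Q_m$ apart. Therefore
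\begin{equation}\label{eq:layer}
S_nu_m(x)\leq B_m(n/Q_m+2)\leq 2^{-m}n+2B_m\quad\text{ for all }x\in\T^1.
\end{equation}

\begin{claim}\label{cl:special}
The finite limits of $S_nr(x)/n$ with $x\in\bigcup_{j\in\Z}R^j(K)$ form the set $2+\Theta$.
\end{claim}
\begin{proof}
Let $x\in K$. The visit $k=0$ to $U_m$ contributes $h_m(x)$ to $S_nu_m(x)$ if $t_m\leq n$, and nothing otherwise. All other visits satisfy $\abs k\geq Q_m>t_m$, so their total contribution $e_{m,n}$ is at most $B_mn/Q_m\leq2^{-m}n$. For fixed $m$, unique ergodicity of $R$ gives $e_{m,n}/n\to\int u_m$. By dominated convergence,
$$\frac{S_nr(x)}n=2+\frac1n\sum_{t_m\leq n}h_m(x)+o(1).$$
By \eqref{eq:theta}, the finite limits for $x\in K$ form the set $2+\Theta$. A point $R^j(x)$ with $j>0$ has the same limit as $x$, if any. If $j<0$, then $S_nr(R^j(x))=\infty$ for large $n$.
\end{proof}

\begin{claim}\label{cl:other}
If the full orbit of $x$ misses $K$ and $S_nr(x)/n$ has a finite limit $l$, then $l=2$.
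\end{claim}
\begin{proof}
Unique ergodicity, applied to the partial sums of the series defining $r$, gives $l\geq2$. The existence of a finite limit also implies that
\begin{equation}\label{eq:small}
\max_{1\leq k\leq n}r(R^k(x))=o(n).
\end{equation}

We first show that for infinitely many $m$, the point $x$ has no visit to $U_{m+1}$ in $[-T_m,T_m]$. Otherwise there is such a visit $k_m$ for every large $m$. Both $k_m$ and $k_{m+1}$ are visits to $U_{m+1}$, and they differ by at most $2T_{m+1}<Q_{m+1}$. So they are equal. Then $k_m$ is eventually equal to some $k$, and $R^k(x)\in\bigcap_m U_m=K$, contrary to our assumption.

Take one of these values of $m$, and put $n=P_m$. Fix $j_0<m$. We estimate $S_nu_j(x)$ in three ranges of $j$.
\begin{itemize}
\item For $j_0<j\leq m$, the sum of these terms is at most $(2^{-j_0}+2/m)\,n$, by \eqref{eq:layer} and the choice of $P_m$.
\item For $m<j<m^*$, we have $S_nu_j(x)=0$. Indeed, a nonzero term would require a visit to $U_j\subset U_{m+1}$ in $(-t_j,n]\subset[-T_m,T_m]$.
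\item For $j\geq m^*$, the functions $u_j$ vanish outside $V_m$, which contains at most one of the points $R(x),\dots,R^n(x)$. The sum of these terms is $o(n)$, by \eqref{eq:small}.
\end{itemize}
Letting $m\to\infty$ along the chosen values, with $j_0$ fixed, we get
$$l\leq c+\sum_{j\leq j_0}\int u_j+2^{-j_0}\leq2+2^{-j_0}.$$
Since $j_0$ is arbitrary, $l=2$.
\end{proof}

As $0\in\Theta$, Claims \ref{cl:special} and \ref{cl:other} prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:analytic}]
Conjugating by $-\mathrm{id}$ if necessary and rescaling time, we may assume that $v=\omega/2$, where $\omega=(\alpha,1)$ and $\alpha$ is irrational. The set
$$\Theta=\{2/a-2:a\in A\sm\{0\}\}$$
is analytic and contains $0$. Let $r$ be given by Proposition \ref{pro:roof}.

The function
$$\theta(\epsilon)=\int_0^1\frac{dt}{\min\{1,\epsilon+(2t-1)^2\}}$$
is a decreasing homeomorphism from $[0,1]$ onto $[1,\infty]$. Thus $\epsilon(x)=\theta^{-1}(r(x))$ is continuous on $\T^1$. Every point of $\T^2$ can be written uniquely as $(x,0)+t\omega$ with $x\in\T^1$ and $0\leq t<1$. At that point put
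$$s=\min\{1,\epsilon(x)+(2t-1)^2\}.$$
This expression equals $1$ for $t=0$ and for $t=1$, so $s$ is continuous on $\T^2$. It is uniformly Lipschitz along the lines of direction $\omega$. Hence the vector field $s\omega$ generates a continuous flow. Let $F$ be the time-one map of the lifted flow on $\R^2$.

The flow has fixed points, because $r$ is infinite somewhere, so $0\in\rpt(F)$. Every point either has a bounded forward orbit in $\R^2$, in which case its rotation vector is $0$, or crosses the circle $\T^1\times\{0\}$ infinitely often. The time needed to go from $(x,0)$ to the next crossing $(R(x),0)$ is $r(x)$. So, starting from $(R(x),0)$, the displacement $n\omega$ is reached at time $S_nr(x)$.

The displacement is monotone along $\omega$. It follows that this orbit has a nonzero rotation vector if and only if $S_nr(x)/n$ has a finite limit $l$, and then the rotation vector is $\omega/l$. By Proposition \ref{pro:roof},
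$$\rpt(F)=\{0\}\cup\{\omega/l:l\in2+\Theta\}=\{av:a\in A\}.$$
Finally, by Theorem \ref{th:mz}(2), $\rho(F)$ is the convex hull of this set, which is the segment from $0$ to $v$.
\end{proof}

\end{document}
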